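\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{K\"ahler Groups, Ball Quotients, and Bestvina--Brady Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem \ref{Theorem1}}
\newtheorem*{thmB}{Theorem \ref{Theorem2}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\G}{\mathbf{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\Ad}{Ad}

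\begin{document}
\maketitle

\section*{Abstract}
Bestvina and Brady showed that the kernel of a map from a right-angled Artin group to $\Z$ can be of type $\FP_2$ without being finitely presented. Our main result is that this also happens for K\"ahler groups, even word hyperbolic ones. We construct a hyperbolic group, which is the fundamental group of a smooth projective surface, and a map from it onto $\Z$ whose kernel is of type $\FP_3$ but is not finitely presented. After inverting $30$, the kernel can be taken of type $\FP_m$ for any given $m$. Along the way we prove that certain compact complex hyperbolic orbifolds have enough holomorphic $1$-forms to span the cotangent space outside a finite set.

\section{Introduction}

This paper compares the homotopical and the homological finiteness properties of normal subgroups of K\"ahler groups. Our examples come from arithmetic quotients of the complex ball and from the binary icosahedral group.

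A \emph{K\"ahler group} is the fundamental group of a compact K\"ahler manifold. It is \emph{projective} if the manifold can be taken to be a smooth projective variety. Dimca, Papadima and Suciu \cite{DPS} used complex Morse theory to construct projective groups of type $\F_{m}$ but not $\FP_{m+1}$. Llosa Isenrich and Py \cite{LP,LP2} found many kernels with these finiteness properties inside K\"ahler groups, including cocompact lattices in $\mathrm{PU}(n,1)$. In these examples the failure of finiteness is visible in homology.

The \emph{Bestvina--Brady kernels} \cite{BB} show that this need not be so in general. They are kernels of maps from right-angled Artin groups to $\Z$, and they include groups of type $\FP_2$ that are not finitely presented. Kropholler and Vigolo \cite{KV} found subgroups of hyperbolic groups with the same two properties. Both constructions use cube complexes in which certain links have a nontrivial perfect fundamental group. They do not carry over directly to K\"ahler groups, whose maps to right-angled Artin groups are severely restricted \cite{Py}.

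The \emph{BNSR invariants} $\Sigma^m(G)$ and $\Sigma^m(G;\Z)$ of Bieri, Neumann, Strebel and Renz \cite{BNS,BR,Renz} record the homotopical and homological finiteness properties of such kernels. For K\"ahler groups, Delzant \cite{Delzant} determined $\Sigma^1$. The higher invariants were studied in \cite{FV,LP,LP2}, and the problem of describing them for aspherical K\"ahler manifolds is raised in \cite{LP}. A basic question is whether the two families agree for K\"ahler groups. As far as we know, no example separating them has been published. We prove:

\begin{theorem}\label{Theorem1}
For every $m$ there is a word hyperbolic group $G$, which is the fundamental group of a smooth complex projective surface, and an epimorphism $G\to\Z$ whose kernel is of type $\FP_3(\Z)$ and of type $\FP_m(\Z[1/30])$, but is not finitely presented.
\end{theorem}

In particular, $\Sigma^3(G;\Z)\not\subseteq\Sigma^2(G)$. So the two families differ for hyperbolic K\"ahler groups, in degree $2$ and in degree $3$.

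The role of the perfect link is played by the binary icosahedral group $P$. We let $P$ act on a ball quotient $Z$ with an isolated fixed point, and then kill $P$ in the orbifold fundamental group of $Z/P$. For this to be useful, $Z$ needs a $P$-invariant holomorphic $1$-form with isolated zeros. Without the invariance, such forms are supplied by a theorem of Eyssidieux \cite{Eyssidieux}; see also \cite{LP}. That argument translates forms by deck transformations, which destroys the invariance. We use Ratner's orbit closure theorem instead, and prove:

\begin{theorem}\label{Theorem2}
Let $n\geq 6$ with $n+1$ prime to $30$. There is a compact ball quotient $Z$ of dimension $n$ with a holomorphic action of $P$ such that:
\begin{enumerate}
\item[(i)] $P$ fixes a point $z_0$ and acts freely on $T_{z_0}Z\setminus\{0\}$;
\item[(ii)] the $P$-invariant holomorphic $1$-forms on $Z$ span the cotangent space at all but finitely many points.
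\end{enumerate}
\end{theorem}

\section{Finiteness properties and the BNSR invariants}

We begin by stating the results on finiteness properties that we will use.

\begin{definition}\rm
A group $H$ is of \emph{type $\F_m$} if it has a classifying space with finite $m$-skeleton. For a commutative ring $R$, it is of \emph{type $\FP_m(R)$} if the trivial $RH$-module $R$ has a free resolution that is finitely generated in degrees at most $m$. Type $\F_2$ means finitely presented.
\end{definition}

For $H$ of type $\F_m$, the invariants $\Sigma^m(H)\subseteq\Sigma^m(H;\Z)$ are sets of rays in $H^1(H;\R)\setminus\{0\}$. We only need the following properties.

\begin{theorem}\cite{BR,Renz}\label{BNSR}
Let $H$ be of type $\F_m$. The set $\Sigma^m(H)$ is open. The kernel of a nonzero homomorphism $\chi:H\to\Z$ is of type $\F_m$ if and only if $\pm\chi\in\Sigma^m(H)$. It is of type $\FP_m(\Z)$ if and only if $\pm\chi\in\Sigma^m(H;\Z)$.
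\end{theorem}

The next theorem rests on Simpson's Lefschetz theory for $1$-forms \cite{Simpson}.

\begin{theorem}\cite[Theorem 6]{LP}\label{LPthm}
Let $Z$ be a closed aspherical K\"ahler manifold of complex dimension $n\ge2$, and let $\beta$ be a holomorphic $1$-form on $Z$ with finitely many zeros. Then $\pm[\mathrm{Re}\,\beta]\in\Sigma^{n-1}(\pi_1Z)$.
\end{theorem}

\begin{lemma}\label{quotient}
Let $K$ be a normal subgroup of a group $H$ of type $\F_m$, and suppose that $H_i(K;R)=0$ for $0<i<m$. Then $N=H/K$ is of type $\FP_m(R)$. If $N$ is of type $\FP_{m+1}(R)$, then $H_m(K;R)$ is a finitely generated $RN$-module.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the universal cover of a $K(H,1)$ with finite $m$-skeleton. The cellular chains $C_*$ of $\mathcal E/K$ with coefficients in $R$ compute $H_*(K;R)$. They are free $RN$-modules, finitely generated in degrees at most $m$. By hypothesis $C_m\to\cdots\to C_0\to R\to0$ is exact, which gives the first claim. If $N$ is of type $\FP_{m+1}(R)$, then the kernel of $C_m\to C_{m-1}$ is finitely generated \cite[VIII.4.3]{Brown}, and so is its quotient $H_m(K;R)$.
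\end{proof}

\section{The icosahedral group and an arithmetic lattice}\label{lattice}

In this section we set up the ball quotients of Theorem \ref{Theorem2}.

The binary icosahedral group $P=\mathrm{SL}_2(\mathbb F_5)$ has order $120$, and
\begin{equation}\label{homology}
H_1(P;\Z)=H_2(P;\Z)=0,\qquad H_3(P;\Z)=\Z/120.
\end{equation}
Let $F=\Q(\sqrt5)$ and $E=\Q(e^{2\pi i/5})$. Klein's matrices give a faithful representation of $P$ of determinant $1$ on $U=E^2$. No element $p\neq1$ fixes a nonzero vector of $U$. By averaging we obtain a $P$-invariant Hermitian form on $U$ that is positive definite at both real places of $F$.

Fix $n\ge 6$ with $n+1$ prime to $30$, and write $n=2k$. Let $(V,h)$ be the orthogonal sum
$$V=U^{k}\oplus Ee,\qquad h(e,e)=-\sqrt5,$$
where $P$ fixes $e$. The form $h$ has signature $(n,1)$ at one real place $\sigma_1$ of $F$, and is positive definite at the other place $\sigma_2$. Let $\G$ be the restriction of scalars from $F$ to $\Q$ of the special unitary group of $h$. Thus $P\subset\G(\Q)=\SU(V,h)$ and $\G(\R)=\SU(n,1)\times\SU(n+1)$. The Lie algebra $\g$ of $\G$ is simple over $\Q$.

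The group $\G(\R)$ acts through $\SU(n,1)$ on the ball $B$ of negative lines in $V\otimes_{\sigma_1}\C$. Let $x_0\in B$ be the line spanned by $e$. Then $P$ fixes $x_0$, and it acts freely on the nonzero vectors of $T_{x_0}B\cong U^k\otimes_{\sigma_1}\C$.

Choose a $P$-stable $\mathcal O_E$-lattice in $V$, and let $\Af$ be the ring of finite adeles of $\Q$. Let $\KK(\ell)\subset\G(\Af)$ be the compact open subgroup that preserves the completed lattice and acts trivially on it modulo $\ell$. Put $\Gamma(\ell)=\G(\Q)\cap\KK(\ell)$. For $\ell\ge3$ this group is torsion-free and is normalized by $P$. It is cocompact, because $h$ is definite at $\sigma_2$. So
$$Z(\ell)=\Gamma(\ell)\backslash B$$
is an aspherical smooth projective variety with an action of $P$. The image $z_0$ of $x_0$ satisfies Theorem \ref{Theorem2}(i).

For a nonempty finite set $S$ of primes, put $G_S=\prod_{p\in S}\G(\Q_p)$. Let $\Lambda_S$ be the group of elements of $\G(\Q)$ that preserve our lattice at every prime outside $S$. The group $\G$ is simply connected, and the unitary group of $h$ is isotropic at every finite place. We therefore have the following standard facts \cite[Chapters 5 and 7]{PR}.
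\begin{enumerate}
\item[(A1)] $\G(\Q)$ is dense in $\G(\R)$, and it is dense in $\G(\Af)$.
\item[(A2)] $\Lambda_S$ is a lattice in $\G(\R)\times G_S$, and its projection to $\G(\R)$ is dense.
\item[(A3)] $\G(\Q_p)$ is generated by one-parameter unipotent subgroups.
\end{enumerate}

We will need to understand the rational elements of an adelic conjugate of $P$.

\begin{lemma}\label{rational}
Let $g\in\G(\Af)$ and $q\in gPg^{-1}$.
\begin{enumerate}
\item[(i)] If some automorphism $\tau$ of $\g$ satisfies $\tau\otimes\Q_p=\Ad(q_p)$ for every prime $p$, then $q\in\G(\Q)$.
\item[(ii)] If $q\in\G(\Q)$ and $q\neq1$, then $q$ has exactly one fixed point in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The automorphism $\tau$ is $F$-linear, since $\Ad(q_p)$ is. It becomes inner over a completion of $F$, so it is inner over $\overline F$. Thus $\tau=\Ad(\gamma)$ for an $\overline F$-point $\gamma$ of the special unitary group, which is unique up to the center. We have $\tau^{120}=1$, and the order $n+1$ of the center is prime to $120$. So exactly one choice of $\gamma$ satisfies $\gamma^{120}=1$. By uniqueness this $\gamma$ is Galois invariant, so it lies in $\SU(V,h)$. The same uniqueness shows that it equals $q$ at every finite place.

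(ii) At each finite place, $q$ is conjugate by an isometry to an element of $P$ whose fixed space is $Ee$. So the fixed space of $q$ is a line $Ew$, and $h(w,w)/h(e,e)$ is a local norm from $E$ at every finite place of $F$. This ratio is positive at $\sigma_2$. By Hilbert reciprocity it is also positive at $\sigma_1$, so $w$ spans a negative line there. Every other eigenline of $q$ is orthogonal to $w$, and hence is positive.
\end{proof}

\section{Holomorphic one-forms and their adelic translates}

Let $\HH$ be the space of holomorphic $1$-forms on $B$ that are invariant under some $\Gamma(\ell)$. These forms are closed, since they come from compact K\"ahler manifolds. Our starting point is the following theorem of Kazhdan and Shimura.

\begin{theorem}\cite{Kazhdan,Shimura}, \cite[Chapter VIII]{BW}\label{nonzero}
Some $Z(\ell)$ has positive first Betti number. Equivalently, $\HH\neq0$.
\end{theorem}

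The group $\G(\Q)$ acts on $\HH$ by $\gamma\varphi=(\gamma^{-1})^*\varphi$. By (A1) this action extends to $\G(\Af)$: if $\varphi$ is $\Gamma(\ell)$-invariant, then $g\varphi=\gamma\varphi$ for any rational $\gamma\in g\KK(\ell)$.

Below we show that $\HH$ can tell apart the translates of a tangent vector under an adelic conjugate of $P$. Rational and irrational elements require different arguments.

\subsection{Distinct points of the ball}

The first argument is a multi-point version of the one in \cite{Eyssidieux}.

\begin{lemma}\label{points}
Let $\xi_1,\dots,\xi_s$ be nonzero tangent vectors at distinct points of $B$, with $s\geq1$. Then $\sum_i\varphi(\xi_i)\neq0$ for some $\varphi\in\HH$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the space of holomorphic functions on $B$ whose differential is a locally uniform limit of elements of $\HH$. It is closed, and by (A1) it is invariant under $\SU(n,1)$. By Theorem \ref{nonzero} it contains a nonconstant function.

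Identify $B$ with the unit ball in $\C^n$. Averaging over the circle shows that $\mathcal F$ contains the homogeneous components of its elements. It is also stable under the complexified Lie algebra of $\SU(n,1)$, which is spanned by the vector fields $\partial_i$, $z_i\partial_j$ and $z_i\sum_jz_j\partial_j$. Start with a nonzero homogeneous element of positive degree. The fields of the first kind produce a nonzero linear function, those of the second kind produce all linear functions, and those of the third kind produce all monomials of higher degree. So $\mathcal F$ contains every polynomial. It remains to choose a polynomial $f$ with $\sum_i df(\xi_i)\ne0$, and to approximate $df$ by elements of $\HH$.
\end{proof}

\subsection{Unrelated points of the adelic quotient}

The second argument uses the following case of Ratner's theorem. Cornut and Vatsal \cite{CV} used that theorem in a similar way to separate Hecke orbits for quaternion algebras.

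\begin{theorem}\cite[Theorem 2]{Ratner}\label{Ratner}
Let $\Delta$ be a lattice in $(\G(\R)\times G_S)^r$. Let $D=\prod_{p\in S}D_p$, where $D_p$ is a closed subgroup of $\G(\Q_p)^r$ generated by one-parameter unipotent subgroups. Then the closure of $\Delta D$ is $\Delta L$, for a closed subgroup $L\supseteq D$ in which $\Delta\cap L$ is a lattice.
\end{theorem}

\begin{proposition}\label{dense}
Let $q_1,\dots,q_r\in G_S$. Assume that for $i\ne j$, no automorphism of $\g$ agrees with $\Ad(q_jq_i^{-1})$ at all the primes of $S$. Then the points
$$\big(\Lambda_S(1,q_1a),\dots,\Lambda_S(1,q_ra)\big),\qquad a\in G_S,$$
are dense in $\big(\Lambda_S\backslash(\G(\R)\times G_S)\big)^r$.
\end{proposition}

\begin{proof}
Put $\Delta=\Lambda_S^r$ and $D=\{(q_1aq_1^{-1},\dots,q_raq_r^{-1}):a\in G_S\}$. Our points form a right translate of the orbit $\Delta D$. By (A3) we may apply Theorem \ref{Ratner}; let $L$ be the resulting group. By (A2) it suffices to show that $L\supseteq G_S^r$.

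Let $\mathbf M\subseteq\G^r$ be the Zariski closure of $\Delta\cap L$, which is defined over $\Q$. We first show that $D_p\subseteq\mathbf M(\Q_p)$ for $p\in S$, by the usual proof of Borel's density theorem. Choose a representation $W$ of $\G^r$ over $\Q$ in which $\mathbf M$ is the stabilizer of a line $\lambda$. Push the finite invariant measure on $L/(\Delta\cap L)$ forward to the orbit of $\lambda$ in $\mathbb P(W\otimes\Q_p)$. We obtain a finite $D_p$-invariant measure whose support contains $\lambda$. A finite measure on projective space that is invariant under a one-parameter unipotent group is supported on the fixed points of that group. So $D_p$ fixes $\lambda$.

Hence the Lie algebra $\mathfrak m\subseteq\g^r$ of $\mathbf M$ maps onto each factor. By Goursat's lemma, its image in the factors $i\neq j$ is either $\g\times\g$ or the graph of an automorphism of $\g$. In the second case, comparing dimensions with the image of the Lie algebra of $D_p$ shows that this automorphism is $\Ad(q_jq_i^{-1})$ at every $p\in S$. We have excluded this. A subalgebra of a product of simple Lie algebras that maps onto every pair of factors is the whole product. Therefore $\mathbf M=\G^r$.

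Now let $L_p=L\cap\G(\Q_p)^r$, a closed normal subgroup of $L$. Its Lie algebra is normalized by the Zariski dense group $\Delta\cap L$, so it is an ideal of $(\g\otimes\Q_p)^r$. This ideal contains the Lie algebra of $D_p$, which projects nontrivially to every simple factor. So $L_p$ is open in $\G(\Q_p)^r$.

Finally, let $u$ be a unipotent element of the $i$th factor $\G(\Q_p)$. By the Jacobson--Morozov theorem, $u$ has conjugates in that factor arbitrarily close to $1$. Since $D_p$ maps onto the $i$th factor, some $D_p$-conjugate of $u$ lies in $L_p$, and so $u\in L_p$. By (A3), $L_p=\G(\Q_p)^r$.
\end{proof}

\subsection{Invariant forms}

Write $\HH^P$ for the space of $P$-invariant elements of $\HH$. We now combine the two arguments.

\begin{proposition}\label{span}
Let $g\in\G(\Af)$. For all but finitely many $x\in B$, the forms $g\varphi$ with $\varphi\in\HH^P$ span the cotangent space at $x$.
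\end{proposition}

\begin{proof}
Put $Q=gPg^{-1}$ and $Q_0=Q\cap\G(\Q)$, so that $g\HH^P=\HH^Q$. By Lemma \ref{rational}(ii), all but finitely many points of $B$ have trivial stabilizer in $Q_0$. Let $x$ be such a point, and suppose that a nonzero $\xi\in T_xB$ is annihilated by $\HH^Q$. Then
\begin{equation}\label{relation}
\sum_{q\in Q}(q\psi)(\xi)=0\qquad\text{for all }\psi\in\HH.
\end{equation}
The points $\gamma^{-1}x$ with $\gamma\in Q_0$ are distinct. So Lemma \ref{points} gives a form $\varphi\in\HH$, invariant under $\Gamma(\ell)$ say, with
\begin{equation}\label{nonvanishing}
\sum_{\gamma\in Q_0}\varphi(\gamma^{-1}\xi)\neq0.
\end{equation}

Write $Q=Q_0q_1\sqcup\dots\sqcup Q_0q_r$. Choose a nonempty finite set $S$ containing the primes that divide $\ell$ and those at which some $q_i$ fails to preserve our lattice. For $i\neq j$ we have $q_jq_i^{-1}\in Q\setminus Q_0$. At a given prime, at most one automorphism of $\g$ agrees with $\Ad(q_jq_i^{-1})$, and by Lemma \ref{rational}(i) it disagrees at some other prime. After enlarging $S$, we may therefore assume that the $S$-components $q_{i,S}$ satisfy the hypothesis of Proposition \ref{dense}.

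Define a continuous function on $\G(\R)\times G_S$ by
$$f(u,a)=\sum_{\gamma\in Q_0}(a\varphi)(u\gamma^{-1}\xi).$$
The components outside $S$ of each $q_i$, and of each element of $\Lambda_S$, commute with $a$ and fix $\varphi$. It follows that $f$ is invariant under left multiplication by $\Lambda_S$, and that
$$\sum_{i=1}^rf(1,q_{i,S}\,a)=\sum_{i=1}^r\sum_{\gamma\in Q_0}(\gamma q_ia\varphi)(\xi)=0$$
for all $a\in G_S$, by \eqref{relation}. By Proposition \ref{dense}, $f(y_1)+\dots+f(y_r)=0$ for all $y_1,\dots,y_r$. Taking every $y_i$ to be the identity contradicts \eqref{nonvanishing}.
\end{proof}

\section{The invariant one-forms of a ball quotient}

In this section we pass from $\HH$ to a single finite level. We prove Theorem \ref{Theorem2} in the following form.

\begin{thmB}
For some $\ell\geq3$, the $P$-invariant holomorphic $1$-forms on $Z(\ell)$ span the cotangent space at all but finitely many points.
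\end{thmB}

\begin{proof}
Let $\ell_j=(j+2)!$, and let $Y_j\subseteq Z(\ell_j)$ be the subvariety on which the $P$-invariant forms fail to span. The covering $Z(\ell_{j+1})\to Z(\ell_j)$ maps $Y_{j+1}$ into $Y_j$, so $\dim Y_j$ is eventually constant. Suppose that this constant is $d\geq1$, and discard initial terms so that $\dim Y_j=d$ for all $j$.

Each $Y_j$ has an irreducible component $W_j$ of dimension $d$, and $W_j$ maps onto a component of $Y_1$. Passing to a subsequence, we may assume that all the $W_j$ map onto the same component $W$. Choose a holomorphic disc $\mathbb D\subset B$ whose image in $Z(\ell_1)$ lies in the smooth locus of $W$. Over that locus, $W_j\to W$ is a covering. So there is $\gamma_j\in\Gamma(\ell_1)$ such that $\gamma_j\mathbb D$ maps into $Y_j$. Passing to a further subsequence, we may assume that $\gamma_j^{-1}$ converges to an element $g$ of the compact group $\KK(\ell_1)$.

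The disc is infinite, so Proposition \ref{span} gives $x\in\mathbb D$ and $\varphi_1,\dots,\varphi_n\in\HH^P$ such that the $g\varphi_i$ form a basis of the cotangent space at $x$. For large $j$, each $\varphi_i$ descends to $Z(\ell_j)$ and satisfies $g\varphi_i=\gamma_j^{-1}\varphi_i=\gamma_j^*\varphi_i$. Hence the $\varphi_i$ form a basis at $\gamma_jx$. This is impossible, since $\gamma_jx$ maps into $Y_j$.
\end{proof}

\begin{corollary}\label{character}
For some $\ell_0\geq3$ there is a nonzero homomorphism $\chi:\Gamma(\ell_0)\to\Z$ that is invariant under conjugation by $P$ and whose kernel is of type $\F_{n-1}$.
\end{corollary}

\begin{proof}
Take the level $\ell_0$ given by the theorem. Let $A$ be the space of $P$-invariant holomorphic $1$-forms on $Z=Z(\ell_0)$, and let $Y$ be the finite set where they fail to span. The pairs $(z,\beta)\in(Z\setminus Y)\times A$ with $\beta(z)=0$ form a variety of dimension $\dim A$. So a general $\beta\in A$ has finitely many zeros.

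By Theorem \ref{LPthm}, $\pm[\mathrm{Re}\,\beta]\in\Sigma^{n-1}(\Gamma(\ell_0))$. This condition is open, and $[\mathrm{Re}\,\beta]$ lies in the rational subspace $H^1(Z;\R)^P$. So the condition also holds for some integral $P$-invariant class $\chi$, and Theorem \ref{BNSR} applies.
\end{proof}

\section{Killing the icosahedral group}

Let $\ell$ be a multiple of $\ell_0$, and put
$$\Gamma=\Gamma(\ell),\qquad\widehat\Gamma=\Gamma\rtimes P,\qquad C=\Gamma x_0\subset B.$$
For $c\in C$, let $P_c$ be the stabilizer of $c$ in $\widehat\Gamma$. It is a conjugate of $P$, and $c$ is its only fixed point. The $P_c$ generate a normal subgroup $K$ of $\widehat\Gamma$, and we define
$$G=\widehat\Gamma/K.$$
We show that $G$ is projective, and that it is hyperbolic for suitable $\ell$.

\subsection{The quotient is projective}

The second half of the following proof is a well-known device, which goes back to Serre's construction of projective varieties with a given finite fundamental group.

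\begin{proposition}\label{projective}
The group $G$ is the fundamental group of a smooth projective surface.
\end{proposition}

\begin{proof}
The orbifold $[Z(\ell)/P]$ has fundamental group $\widehat\Gamma$. The group $P$ acts freely on a punctured ball around $z_0$, so the image of $z_0$ is an isolated quotient singularity of the projective variety $Z(\ell)/P$. Resolve this one point, and keep the orbifold structure everywhere else. The result is an effective complex orbifold $\mathcal O$ whose underlying variety is projective. A resolution of a quotient singularity has a simply connected neighborhood of its exceptional set \cite[Theorem 7.8]{Kollar}. So van Kampen's theorem gives $\pi_1^{\mathrm{orb}}(\mathcal O)=\widehat\Gamma/K=G$.

Let $M\to\mathcal O$ be the projectivization of the sum of three trivial line bundles and three copies of the tangent bundle of $\mathcal O$. Its fibers are simply connected, so $\pi_1^{\mathrm{orb}}(M)=G$. Its underlying variety is projective, because a power of the tautological quotient line bundle descends to it and is relatively ample.

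A nontrivial element of a local group of $\mathcal O$ acts nontrivially on the tangent space. Hence each of its eigenspaces in our vector bundle has codimension at least $3$. The points of $M$ with nontrivial isotropy therefore form a subvariety of codimension at least $3$. Its complement $M^\circ$ is a smooth quasi-projective variety with $\pi_1(M^\circ)=G$.

A general linear section of dimension $2$ of the underlying variety of $M$ lies in $M^\circ$, and it is smooth and projective. Its fundamental group is $\pi_1(M^\circ)$, by the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2]{GM}.
\end{proof}

\subsection{The quotient is hyperbolic}

We use the theory of rotating families of Dahmani, Guirardel and Osin. Its application to finite groups at widely spaced cone points is pointed out in \cite{BDDKPS}.

\begin{definition}\rm
Let $\widehat\Gamma$ act isometrically on a $\delta$-hyperbolic geodesic space $X$, with $\delta>0$. Let $C\subset X$ be an invariant set, and let $(P_c)_{c\in C}$ be an equivariant family of subgroups such that $P_c$ fixes $c$. The family is \emph{very rotating} if the following holds for all $c\in C$ and $g\in P_c\setminus\{1\}$: whenever $d(x,c)$ and $d(y,c)$ lie in $[20\delta,40\delta]$ and $d(gx,y)\le15\delta$, every geodesic from $x$ to $y$ contains $c$.
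\end{definition}

\begin{theorem}\cite[Theorem 5.3 and Proposition 5.28]{DGO}\label{DGO}
There is a constant $\kappa$ with the following property. Suppose that the family is very rotating, and that distinct points of $C$ are at distance at least $\kappa\delta$. Then the group $K$ generated by the $P_c$ is the free product of some of the $P_c$, and $X/K$ is Gromov hyperbolic.
\end{theorem}

\begin{proposition}\label{hyperbolic}
For a suitable multiple $\ell$ of $\ell_0$, the group $G$ is word hyperbolic, and $K$ is a free product of groups $P_c$, with one factor for each $K$-orbit in $C$.
\end{proposition}

\begin{proof}
Scale the metric on $B$ so that its curvature is at most $-1$. There is $\theta>0$ such that every nontrivial element of $P_c$ moves every direction at $c$ through an angle at least $\theta$. By comparison with the hyperbolic plane, there is $R>0$ with the following property:
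\begin{equation}\label{angle}
\text{if }\angle_c(x,y)\geq\theta/2,\text{ then the geodesic }[x,y]\text{ passes within }R\text{ of }c.
\end{equation}
Put $r=R+1$. Let $\rho$ be the least distance between distinct points of $C$. Since $\Gamma(\ell_0)$ acts freely and properly on $B$, we can make $\rho$ as large as we like by the choice of $\ell$.

Assume that $\rho\geq4r$. Let $X$ be obtained from $B$ by collapsing the closed ball of radius $r$ about each $c\in C$ to a point, again called $c$, and give $X$ the induced length metric. Then $X$ is a proper geodesic space on which $\widehat\Gamma$ acts properly and cocompactly. A path travels at least $2r$ between two different balls, and it saves at most $2r$ in each ball. So $d_X\le d_B\le 2d_X+4r$. Hence $X$ is $\delta$-hyperbolic for some $\delta\geq r$ that does not depend on $\ell$. Now choose $\ell$ so that $\rho\geq(\kappa+200)\delta+2r$.

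We check that the family is very rotating. Let $c,g,x,y$ be as in the definition. The geodesics of $X$ considered below stay within $100\delta$ of $c$, so they meet no other point of $C$. A geodesic of $X$ from $gx$ to $y$ stays at distance at least $5\delta$ from $c$. It is therefore a geodesic of $B$ that misses the ball of radius $r$ about $c$. By \eqref{angle}, $\angle_c(gx,y)<\theta/2$, and so $\angle_c(x,y)>\theta/2$. Applying \eqref{angle} again gives
$$d_B(x,y)\geq d_B(x,c)+d_B(c,y)-2R>d_X(x,c)+d_X(c,y).$$
A geodesic of $X$ from $x$ to $y$ that avoided $c$ would have length at least $d_B(x,y)$, which is too long. So every such geodesic contains $c$.

Theorem \ref{DGO} now applies. The group $G$ acts properly and cocompactly on the proper hyperbolic geodesic space $X/K$, so it is word hyperbolic. Each $P_c$ is finite, so it is conjugate in $K$ into exactly one free factor. Having the same order, it is conjugate to that factor. Finally, $P_c$ and $P_{c'}$ are conjugate in $K$ exactly when $c'\in Kc$.
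\end{proof}

\section{The kernel of the character}

We can now assemble the example. The following statement implies Theorem \ref{Theorem1}, because $n$ may be any positive multiple of $30$.

\begin{thmA}
Let $n\geq6$ with $n+1$ prime to $30$, and let $\ell$ be as in Proposition \ref{hyperbolic}. The hyperbolic projective group $G$ has an epimorphism to $\Z$ whose kernel $N$ is of type $\FP_3(\Z)$ and of type $\FP_{n-1}(\Z[1/30])$, but is neither finitely presented nor of type $\FP_4(\Z)$.
\end{thmA}

\begin{proof}
Restrict the character $\chi$ of Corollary \ref{character} to $\Gamma$, and rescale it so that it is onto $\Z$. Since $\chi$ is $P$-invariant, it extends to $\widehat\Gamma=\Gamma\rtimes P$ with $\chi(P)=0$. The kernel $H$ of this extension is commensurable with the kernel in Corollary \ref{character}, so $H$ is of type $\F_{n-1}$. It contains $K$. Thus $\chi$ descends to an epimorphism $G\to\Z$ with kernel $N=H/K$.

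By Proposition \ref{hyperbolic}, for every commutative ring $R$ and every $i>0$,
\begin{equation}\label{Khomology}
H_i(K;R)=\bigoplus_{c\in K\backslash C}H_i(P_c;R).
\end{equation}
For $R=\Z$ this vanishes when $i=1,2$, by \eqref{homology}. For $R=\Z[1/30]$ it vanishes for all $i>0$, since $|P|$ is invertible in $R$. By Lemma \ref{quotient}, $N$ is of type $\FP_3(\Z)$ and of type $\FP_{n-1}(\Z[1/30])$.

Define the \emph{height} of a point $\gamma x_0\in C$ to be $\chi(\gamma)$. This is well defined and $H$-invariant, and every integer occurs as a height. For $t\geq0$, let $K_t$ be the subgroup generated by those $P_c$ for which the height of $c$ lies in $[-t,t]$. Each $K_t$ is normal in $H$, and $K$ is their increasing union. By Proposition \ref{hyperbolic}, $K/K_t$ is the free product of the factors whose height lies outside $[-t,t]$, so $K_t\neq K$. Hence $K$ is not the normal closure in $H$ of a finite set. Since $H$ is finitely generated, $N=H/K$ is not finitely presented.

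Finally, group the summands of \eqref{Khomology} by height, with $i=3$ and $R=\Z$. By \eqref{homology}, this writes $H_3(K;\Z)$ as a direct sum of infinitely many nonzero $\Z N$-submodules, so it is not finitely generated. By Lemma \ref{quotient}, $N$ is not of type $\FP_4(\Z)$.
\end{proof}

Hyperbolic groups are of type $\F_m$ for all $m$, so all the invariants of $G$ are defined. Theorem \ref{BNSR} gives the following.

\begin{corollary}
Both $\chi$ and $-\chi$ lie in $\Sigma^3(G;\Z)$, and at least one of them lies outside $\Sigma^2(G)$. In particular, $\Sigma^2(G)\neq\Sigma^2(G;\Z)$ and $\Sigma^3(G)\neq\Sigma^3(G;\Z)$.
\end{corollary}

\begin{remark}\rm
Over $\Z$ our construction stops at $\FP_3$, because $H_3(P;\Z)\neq0$. We do not know whether a K\"ahler group can map onto $\Z$ with a kernel of type $\FP_\infty(\Z)$ that is not finitely presented. We also do not claim that $G$ is torsion-free, or that the surface in Proposition \ref{projective} is aspherical.
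\end{remark}

\begin{thebibliography}{99}

\bibitem{BB} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997), 445--470.

\bibitem{BDDKPS} M. Bestvina, R. Dickmann, G. Domat, S. Kwak, P. Patel, and E. Stark, \emph{Free products from spinning and rotating families}, \textsf{arXiv:2010.10735}.

\bibitem{BNS} R. Bieri, W. Neumann, and R. Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987), 451--477.

\bibitem{BR} R. Bieri and B. Renz, \emph{Valuations on free resolutions and higher geometric invariants of groups}, Comment. Math. Helv. 63 (1988), 464--497.

\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, Amer. Math. Soc., 2000.

\bibitem{Brown} K. S. Brown, \emph{Cohomology of groups}, Springer, 1982.

\bibitem{CV} C. Cornut and V. Vatsal, \emph{CM points and quaternion algebras}, Doc. Math. 10 (2005), 263--309.

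\bibitem{DGO} F. Dahmani, V. Guirardel, and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017), no. 1156.

\bibitem{Delzant} T. Delzant, \emph{L'invariant de Bieri--Neumann--Strebel des groupes fondamentaux des vari\'et\'es k\"ahl\'eriennes}, Math. Ann. 348 (2010), 119--125.

\bibitem{DPS} A. Dimca, S. Papadima, and A. Suciu, \emph{Non-finiteness properties of fundamental groups of smooth projective varieties}, J. Reine Angew. Math. 629 (2009), 89--105.

\bibitem{Eyssidieux} P. Eyssidieux, \emph{Orbifold K\"ahler groups related to arithmetic complex hyperbolic lattices}, \textsf{arXiv:1805.00767}.

\bibitem{FV} S. Friedl and S. Vidussi, \emph{Virtual algebraic fibrations of K\"ahler groups}, \textsf{arXiv:1704.07041}.

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

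\bibitem{Kazhdan} D. Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. 32 (1977), 235--248.

\bibitem{Kollar} J. Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993), 177--215.

\bibitem{KV} R. Kropholler and F. Vigolo, \emph{Hyperbolic groups with almost finitely presented subgroups}, Groups Geom. Dyn. 16 (2022).

\bibitem{LP} C. Llosa Isenrich and P. Py, \emph{Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices}, Invent. Math. 235 (2024), 233--254. \textsf{arXiv:2204.05788}.

\bibitem{LP2} C. Llosa Isenrich and P. Py, \emph{Groups with exotic finiteness properties and complex Morse theory}, \textsf{arXiv:2310.04073}.

\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Py} P. Py, \emph{Coxeter groups and K\"ahler groups}, Math. Proc. Cambridge Philos. Soc. 155 (2013), 557--566.

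\bibitem{Ratner} M. Ratner, \emph{Raghunathan's conjectures for Cartesian products of real and $p$-adic Lie groups}, Duke Math. J. 77 (1995), 275--382.

\bibitem{Renz} B. Renz, \emph{Geometrische Invarianten und Endlichkeitseigenschaften von Gruppen}, dissertation, Frankfurt, 1988.

\bibitem{Shimura} G. Shimura, \emph{Automorphic forms and the periods of abelian varieties}, J. Math. Soc. Japan 31 (1979), 561--592.

\bibitem{Simpson} C. Simpson, \emph{Lefschetz theorems for the integral leaves of a holomorphic one-form}, Compositio Math. 87 (1993), 99--113.

\end{thebibliography}
\end{document}
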